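\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\gr}{gr}
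\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}

\title{Tannaka groups of singular subvarieties of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a complex abelian variety of dimension $g\geq 59$ and let $X\subset A$ be an integral subvariety of positive dimension with trivial stabilizer. Assume either that $A$ is simple, in which case $X$ may have arbitrary singularities, or that $X$ is smooth with ample normal bundle. We prove that, if $X$ has codimension at least $3$, the derived neutral component of its convolution Tannaka group is a classical group in its standard representation if and only if $X$ is not a sum of two subvarieties of positive dimension. In codimension $1$ and $2$ the same holds, with spin representations as the only possible exceptions. We give applications to the degeneracy loci of Tannaka groups in families and to the sum maps of $X$.
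\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\noindent Let $A$ be a complex abelian variety of dimension $g\geq 3$ and let $X\subset A$ be a subvariety of dimension $d$, with $0<d<g$. Convolution of perverse sheaves attaches to the intersection complex $\delta_X$ a reductive group, together with a faithful representation $V_X$ of dimension $\chi(A,\delta_X)$ \cite{KW}. Write $G_X$ for the derived subgroup of its neutral component. The basic problem of the theory is to say which features of $X$ this group sees. The answer is the main geometric input of the finiteness and big monodromy theorems of \cite{LS,KM23,KM25,JKLM}. It is also what gives a geometric meaning to the degeneracy loci of Cadoret and Liu \cite{CL}. They show that $G_X$ is generically constant in a family, but to interpret the exceptional fibers they rely on a classification which is only available for smooth subvarieties.

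Assume that $X$ has trivial stabilizer in $A$, so that $V_X$ is an irreducible representation of $G_X$. One says that $G_X$ is \emph{big} if it is $\mathrm{SL}(V_X)$, $\mathrm{SO}(V_X)$ or $\mathrm{Sp}(V_X)$. Which of the three occurs is then easy to tell. It is $\mathrm{SL}$ unless $-X$ is a translate of $X$, in which case it is $\mathrm{SO}$ for $d$ even and $\mathrm{Sp}$ for $d$ odd. Say that $X$ is a \emph{sum} if $X=Y_1+Y_2$ for subvarieties $Y_1,Y_2\subset A$ of positive dimension. Products and symmetric powers of curves are sums, and they are the obstructions to bigness in the following result.

\begin{fact}[\cite{JKLM}, \cite{KLM}]\label{Fact:Smooth}
Let $X$ be smooth, with ample normal bundle and trivial stabilizer, and let $d<(g-1)/2$. If $-X$ is a translate of $X$ and $d\geq (g-1)/4$, assume that $\dim V_X$ is not of the form $2^{2m-1}$ with $3\leq m\leq d$ and $m\equiv d \bmod 2$. Then $G_X$ is big if and only if $X$ is neither a product nor a symmetric power $\Sym^dC$, $d\geq 2$, of a curve.
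\end{fact}

\noindent Smooth hypersurfaces are treated in \cite{LS}, and a class of singular subvarieties, under additional hypotheses, in \cite{KM25}. For smooth $X$ the characteristic cycle of $\delta_X$ is irreducible. This forces $V_X$ to be minuscule and leaves a short list of cases. For arbitrary $X$ the characteristic cycle is unknown and there is no such list to start from.

We remove both the smoothness assumption and the bound on $d$. Write $\Omega_A:=H^0(A,\Omega^1_A)$, so that $T^*A=A\times \Omega_A$. Say that $X$ is \emph{microlocally nondegenerate} if, for every non-zero quotient abelian variety $A\twoheadrightarrow B$, the projection $\Char(\delta_X)\to \Omega_A$ from the characteristic variety has finite fiber over a general point of $\Omega_B\subset \Omega_A$. For $B=A$ the condition is empty. So it holds in each of the following cases:
\begin{itemize}
\item[-] $A$ is simple and $X$ is \emph{any} subvariety;
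\item[-] $A$ is arbitrary and $X$ is smooth with ample normal bundle (all the fibers over $\Omega_A\setminus\{0\}$ are then finite).
\end{itemize}

\begin{theorem}\label{MT}
Assume $g\geq 59$. Let $X\subset A$ be microlocally nondegenerate with trivial stabilizer.
\begin{enumerate}
\item If $X$ is a sum, then $G_X$ is not big.
\item If $X$ is not a sum, then either $G_X$ is big, or $d\geq g-2$, the Lie algebra of $G_X$ is orthogonal and $V_X$ is a spin or half-spin representation.
\end{enumerate}
In particular, if $d\leq g-3$ or if $\chi(A,\delta_X)$ is not a power of $2$, then $G_X$ is big if and only if $X$ is not a sum.
\end{theorem}

\noindent We do not know whether the spin case actually occurs. The bound $59$ comes from $E_8$ and is unlikely to be optimal, but some bound is needed in both directions. The theta divisor of a general Jacobian of dimension $3$ is a sum and has group $\mathrm{SO}_6$. The Fano surface of a general cubic threefold has group $E_6$ \cite{Kr16} and is not a sum \cite{Schreieder}. The following holds in every dimension.

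\begin{theorem}\label{MTBis}
Let $X\subset A$ be microlocally nondegenerate with trivial stabilizer.
\begin{enumerate}
\item If $X$ is not a sum, the Lie algebra of $G_X$ is simple.
\item If $G_X$ has a factor of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$, then $g$ is at most $6$, $16$, $17$, $28$ or $58$ respectively.
\end{enumerate}
\end{theorem}

\noindent Theorem \ref{MT} identifies the points of the degeneracy locus $S_{\cP}^{\mathrm{geo},\circ,\mathrm{der}}$ of \cite{CL}. For families of subvarieties satisfying its hypotheses, a big group drops exactly where the fiber becomes a sum or becomes symmetric (Corollary \ref{Cor:Families}). It also has the following consequence, whose statement involves no Tannaka groups.

\begin{corollary}[Corollary \ref{Cor:SumMaps}]
Let $A$ be simple of dimension $g\geq 59$, let $X\subset A$ have trivial stabilizer, and let $p\geq 2$ with $pd<g$. Then the sum map $\Sym^pX\to A$ is birational onto its image if and only if $X$ is not a sum.
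\end{corollary}

\noindent The proofs combine two known structures. By Kr\"amer \cite{Kr21,Kr22}, each weight $\nu$ of the Tannaka group defines a subvariety $Z_\nu\subset A$, with $Z_{\nu+\nu'}\subset Z_\nu+Z_{\nu'}$, and $X$ is one of the $Z_\nu$. By Kr\"amer, Lehn and Maculan \cite{KLM}, the Hodge decomposition is given by a cocharacter $\lambda$, which they play against Hodge number estimates to treat $E_6$ and $E_7$. The new ingredient is the inequality
\begin{equation}\label{Eq:Key}
\dim Z_\nu\;\leq\;\#\{\langle w\nu,\lambda\rangle \;|\; w\in W\}-1,
\end{equation}
where $W$ is the Weyl group. It holds for all \emph{rational} weights, including those which come from no perverse sheaf. For the weight of $X$ it is an equality, so that any decomposition of this weight into dominant weights decomposes $X$ as a sum. This leaves the fundamental weights, which we sort out using the positivity of Fourier--Mukai transforms of Hodge bundles. For other recent work on sums of subvarieties, in the case of theta divisors, see \cite{Chen,MP}.

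\medskip

\noindent\textbf{Organization of the paper.} Section \ref{Sec:Review} recalls the relation between Tannaka groups and characteristic cycles and draws the consequences of microlocal nondegeneracy. Section \ref{Sec:Hodge} constructs the Hodge bundles and proves (\ref{Eq:Key}) and the positivity estimates. Theorems \ref{MTBis} and \ref{MT} are proved in Section \ref{Sec:Proofs}. The applications are in Section \ref{Sec:App}.

\medskip

\begin{center}\textbf{Notation and conventions}\end{center}

\noindent Subvarieties are closed and integral. A subvariety $Z\subset A$ is \emph{nondegenerate} if $\dim\pi(Z)=\min\{\dim Z,\dim B\}$ for every quotient $\pi:A\twoheadrightarrow B$. It is \emph{symmetric} if $-Z$ is a translate of $Z$. We write $[n]Z$ for its image under multiplication by $n$ and $\Lambda_Z\subset T^*A$ for its conormal variety. The degree of $\Lambda_Z\to\Omega_A$ is positive if and only if $Z$ has finite stabilizer, and $\Lambda_Z$ is then called \emph{clean}.

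Projective bundles parametrize lines. Perverse sheaves have complex coefficients, and characteristic classes have rational ones. We write $\FM$ for the Fourier--Mukai transform from $A$ to $\hat A$, on complexes and on cohomology. It maps $H^{2g-2j}(A)$ bijectively onto $H^{2j}(\hat A)$, and Pontryagin products to cup products. Root systems are numbered as in Bourbaki.

\section{Tannaka groups and characteristic cycles}\label{Sec:Review}

\subsection{Normalization}\label{Sec:Normalization}
A semisimple perverse sheaf $P$ on $A$ generates, modulo negligible objects (those of Euler characteristic $0$), a Tannakian category $\langle P\rangle$. We write $\omega$ for a fiber functor and $G(P)$ for the Tannaka group, which is reductive. We represent each object of $\langle P\rangle$ by a direct sum of non-negligible simple perverse sheaves. Each of these is a direct summand of a convolution product of copies of $P$ and $P^\vee$.

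\begin{fact}[\cite{KW}, \cite{W}, {\cite[\S1, \S3]{JKLM}}]\label{Fact:Basic}\leavevmode
\begin{enumerate}
\item For $Q\in\langle P\rangle$, the dimension of $\omega(Q)$ is $\chi(A,Q)$, which is also the degree of the characteristic cycle $\CC(Q)$ over $\Omega_A$. The objects of dimension one are the skyscraper sheaves of rank one.
\item The derived subgroup of $G(P)^\circ$ and its action on $\omega(P)$ do not change if $P$ is translated or replaced by $[n]_*P$. For $n$ sufficiently divisible, $G([n]_*P)$ is connected.
\item If $X$ has trivial stabilizer, $V_X$ is irreducible under $G_X$. It is self-dual if and only if $X$ is symmetric, and the invariant bilinear form is then $(-1)^d$-symmetric.
\end{enumerate}
\end{fact}

\noindent Call a finite collection of subvarieties $X_i$ with trivial stabilizers \emph{normalized} if $G(\bigoplus_i\delta_{X_i})$ is connected and semisimple. This can always be achieved. First translate the $X_i$ so that each $\det V_{X_i}$ is trivial. Then replace $X_i$ by $[n]X_i$, noting that $[n]_*\delta_{X_i}=\delta_{[n]X_i}$.

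These operations preserve microlocal nondegeneracy and the triviality of the stabilizer. Moreover,
\begin{equation}\label{Eq:SumIsogeny}
X\text{ is a sum}\iff [n]X\text{ is a sum}.
\end{equation}
Indeed, suppose $[n]X=Y_1+Y_2$ and let $Y_i'$ be a component of $[n]^{-1}Y_i$. Then $Y_1'+Y_2'$ is a component of $[n]^{-1}[n]X$, hence a translate of $X$.

\subsection{Nondegeneracy}
The first lemma is classical; see \cite{Deb95}.

\begin{lemma}\label{Lem:Sum}
Let $Y,Z\subset A$ be subvarieties.
\begin{enumerate}
\item If $Y+Z$ has finite stabilizer, then $\dim(Y+Z)=\dim Y+\dim Z$.
\item If $Y$ is nondegenerate, then $\dim(Y+Z)=\min\{g,\dim Y+\dim Z\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise, for general $x\in Y+Z$ there is an integral curve $C\subset Y\cap(x-Z)$. Viewed in $\Lie A$, all its tangent lines lie in $T_x(Y+Z)$. Hence so does the Lie algebra of the abelian subvariety generated by $C-C$. There are only countably many abelian subvarieties, so a non-zero one is tangent to $Y+Z$ everywhere and stabilizes it.

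(2) Let $K$ be the neutral component of the stabilizer of $Y+Z$ and let $\pi:A\to A/K$ be the quotient. If $K\neq A$, then $\pi(Y)\neq A/K$, so $\dim\pi(Y)=\dim Y$. By (1), $\dim(Y+Z)=\dim K+\dim Y+\dim\pi(Z)\geq\dim Y+\dim Z$.
\end{proof}

\begin{lemma}\label{Lem:Nondeg}
Let $X$ be microlocally nondegenerate. There is a finite set of rank one local systems on $A$ such that the following holds for every perverse sheaf $Q$ which, up to shift, is a direct summand of a convolution product of copies of $\delta_X$ and $\delta_X^\vee$.
\begin{enumerate}
\item If $Z\neq A$ and $\Lambda_Z\subset\Char(Q)$, then $Z$ is nondegenerate. In particular $\Lambda_Z$ is clean.
\item For every rank one local system $\LL$ outside the finite set, $H^i(A,Q\otimes\LL)=0$ for $i\neq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the estimate for proper direct images \cite[Prop. 5.4.4]{KS}, the fiber of $\Char(Q_1*Q_2)$ over $\xi\in\Omega_A$ lies in the sum of the fibers of the $\Char(Q_i)$. So $\Char(Q)$ has finite fiber over a general point of each $\Omega_B\neq0$.

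Suppose that $\pi:A\twoheadrightarrow B$ satisfies $\pi(Z)\neq B$ and $\dim\pi(Z)<\dim Z$. After dividing $B$ by the stabilizer of $\pi(Z)$, we may assume that $\Lambda_{\pi(Z)}$ dominates $\Omega_B$. For general $(y,\xi)\in\Lambda_{\pi(Z)}$, the form $\xi$ is conormal to $Z$ along a positive-dimensional subset of $Z\cap\pi^{-1}(y)$. This is a contradiction.

(2) By duality and the K\"unneth formula it suffices to treat $Q=\delta_X$. Fix $i\neq0$. By \cite{Sch}, the set of $\LL$ with $H^i(A,Q\otimes\LL)\neq 0$ is a finite union of sets $\{\LL_0\otimes\pi^*\LL'\}$. Here $\pi:A\twoheadrightarrow B$ is a quotient and $\LL'$ runs over all rank one local systems on $B$. We must show that $B=0$.

If not, put $K:=R\pi_*(Q\otimes\LL_0)$. By generic vanishing on $B$, the perverse sheaf ${}^pH^i(K)$ is not negligible. So, for general $\xi\in\Omega_B$, it has non-zero vanishing cycles at some point for a local primitive $f$ of $\xi$. On the other hand, the vanishing cycles of $Q\otimes\LL_0$ for $f\circ\pi$ are perverse and, by assumption, have finite support. They are therefore concentrated in degree $0$. Vanishing cycles commute with $R\pi_*$ and with ${}^pH^i$, so those of ${}^pH^i(K)$ are zero. This is a contradiction.
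\end{proof}

\subsection{Weights and conormal varieties}\label{Sec:Weights}
Let $X$ be normalized and put $G:=G(\delta_X)=G_X$. Fix a maximal torus $T\subset G$, with Weyl group $W$. Let $\XX$ be the weight lattice of the universal cover of $G$, so that $X^*(T)\subset\XX\subset\XX_\Q$. Choose a countable algebraically closed subfield $k_0\subset\C$ over which $A$ and all the components of the $\CC(Q)$, $Q\in\langle\delta_X\rangle$, are defined. Let $\xi\in\Omega_A$ be very general, and in particular generic over $k_0$.

\begin{fact}[{\cite[\S2]{Kr21}}, see also {\cite[\S5]{JKLM}}]\label{Fact:Weights}
There is a homomorphism $x:X^*(T)\to A(\C)$ such that, for every $Q\in\langle\delta_X\rangle$, the fiber of $\CC(Q)$ over $\xi$ is the zero-cycle $\sum_\nu\dim\omega(Q)_\nu\cdot[x(\nu)]$.
\end{fact}

\noindent Let $Z_\nu\subset A$ be the Zariski closure of $x(\nu)$ over $k_0$. The point $(x(\nu),\xi)$ is generic over $k_0$ on the component of $\CC(Q)$ containing it, so this component is $\Lambda_{Z_\nu}$. In particular $Z_\nu\neq A$. By definition,
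\[
Z_{\nu+\nu'}\subset Z_\nu+Z_{\nu'},\qquad Z_{n\nu}=[n]Z_\nu .
\]
For $\nu\in\XX_\Q$ we may thus set
\[
r(\nu):=\dim Z_{n\nu}\quad(n\geq1,\ n\nu\in X^*(T)),\qquad \rho(\nu):=\max_{w\in W}r(w\nu)\leq g-1 .
\]
For $\nu\in X^*(T)$, let $\Lambda(\nu)$ be the clean part of the characteristic cycle of the virtual object with character $\sum_{w\in W}e^{w\nu}$. By Fact \ref{Fact:Weights} it is effective, and its components are the $\Lambda_{Z_{w\nu}}$.

Finally, recall the Chern--Mather classes of a conic Lagrangian cycle $\Lambda$ (compare \cite[\S3]{Kr21}). If $h$ is the hyperplane class on $\PP(\Omega_A)$, they are defined by
\[
[\PP\Lambda]=\sum_{j=0}^{g-1}c_j(\Lambda)\,h^j\in H^{2g}(A\times\PP(\Omega_A)),\qquad c_j(\Lambda)\in H^{2g-2j}(A).
\]
Cutting $\PP\Lambda_Z$ by general hyperplanes shows that $c_j(\Lambda_Z)$ is the class of an effective $j$-cycle on $Z$. It is $[Z]$ for $j=\dim Z<g$, and $0$ for $j>\dim Z$. The zero section does not contribute.

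\section{Hodge bundles}\label{Sec:Hodge}

\subsection{Construction}
We use polarizable complex Hodge modules, with right $\mathcal D$-modules, as in \cite[\S2]{KLM}. Up to twist, those which occur below are direct summands of complexified Hodge modules in the sense of \cite{Saito}. For $u\in\hat A$, write $\cL_u$ for the corresponding line bundle on $A$ and $\LL_u$ for the corresponding unitary local system.

\begin{fact}[{\cite[\S2]{KLM}}]\label{Fact:KLM}
Let $\cM$ be a polarizable Hodge module on $A$ with underlying perverse sheaf $P$, and let $G(\cM)$ be its Tannaka group. Then $G(\cM)$ is an extension by $G(P)$ of a torus, namely the Tannaka group of the objects of $\langle\cM\rangle$ supported at the origin. If $H^i(A,P\otimes\LL_u)=0$ for $i\neq0$, then $H^0(A,-\otimes\LL_u)$ is a fiber functor, and its Hodge decomposition is the weight decomposition of a cocharacter of $G(\cM)$.
\end{fact}

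\noindent Apply this to the sum of the intersection complexes of a normalized collection $(X_i)$. Then $G(\cM)$ is connected and reductive, with derived group $G=G(P)$. So each simple object of $\langle P\rangle$ underlies a simple Hodge module, unique up to twist by a Hodge structure of rank one.

Let $\lambda$ be the component in $G$ of the cocharacter giving the grading $\gr^p_F$. It is a rational cocharacter which is integral on roots. We choose $T$ and the positive roots so that $\lambda$ is dominant. Define the \emph{width} of a weight $\nu\in\XX_\Q$ by
\[
\wid(\nu):=\max_{w\in W}\langle w\nu,\lambda\rangle-\min_{w\in W}\langle w\nu,\lambda\rangle .
\]
The space $H^0(A,\delta_{X_i}\otimes\LL_u)$ is a summand of the middle cohomology of a resolution of $X_i$ with unitary coefficients. Hence
\begin{equation}\label{Eq:Width}
\wid(\nu)\leq\dim X_i\quad\text{for every weight $\nu$ of $V_{X_i}$}.
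\end{equation}
We also put
\[
m(\nu):=\#\{\langle w\nu,\lambda\rangle\;|\;w\in W\}-1 .
\]
For $\nu\in\XX$ the numbers $\langle w\nu,\lambda\rangle$ differ by integers, so that $m(\nu)\leq\wid(\nu)$.

\medskip

\noindent \emph{For the rest of this section, $X$ is normalized and microlocally nondegenerate, and $\cM$ is its intersection complex.} Let $U\subset\hat A$ be the complement of a non-empty finite set containing all $u$ for which $\LL_u$ is excluded in Lemma \ref{Lem:Nondeg} (2). The even cohomology of $U$ is the graded ring
\[
R=\bigoplus_{j=0}^{g-1}R^j,\qquad R^j:=H^{2j}(\hat A)=H^{2j}(U).
\]
For $\cN\in\langle\cM\rangle$ set
\[
\cE^p(\cN):=\FM(\gr^F_{-p}\DR\cN)|_U,\qquad \cE(\cN):=\bigoplus_p\cE^p(\cN).
\]
By strictness \cite{Saito,PS},
\begin{equation}\label{Eq:Strict}
H^i(A,\gr^F_{-p}\DR\cN\otimes\cL_u)=\gr_F^pH^i(A,\cN\otimes\LL_u)\qquad(u\in\hat A).
\end{equation}
So $\cE^p(\cN)$ is a vector bundle with fibers $\gr^p_FH^0(A,\cN\otimes\LL_u)$. The same construction gives $0$ on the negligible summands of convolution products.

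The functor $\gr^F\DR$ commutes with external products and proper direct images, and $\FM$ turns convolution into tensor product. We get graded isomorphisms $\cE(\cN_1*\cN_2)\simeq\cE(\cN_1)\otimes\cE(\cN_2)$. Their compatibility with the associativity and commutativity constraints can be checked on fibers, where it is part of Fact \ref{Fact:KLM}. Thus $\cE$ is an exact tensor functor to graded vector bundles on $U$, and it is constant on the objects supported at the origin. (For related realizations of Tannaka groups as structure groups, see \cite{Kr22,Yun}.)

By Tannaka duality, $\cE$ is given by a torsor $\cT$ on $U$ under the centralizer $L\subset G$ of $\lambda$. More precisely, for $\cN$ simple, the $\cE^p(\cN)$ are the bundles associated with the eigenspaces of $\lambda$ on $\omega(\cN)$, up to a shift of $p$. Let $W_\lambda$ be the Weyl group of $L$. The characteristic classes of $\cT$ define a homomorphism of graded rings
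\[
\phi:\Sym(\XX_\Q)^{W_\lambda}\longrightarrow R .
\]

\subsection{Chern characters}
For $\nu\in\XX_\Q$ and $0\leq j\leq g-1$, define
\[
\Phi_j(\nu;t):=\frac1{j!}\sum_{a\in\Q}e^{at}\;\phi\Big(\sum_{w\in W,\ \langle w\nu,\lambda\rangle=a}(w\nu)^j\Big)\in R^j[[t]].
\]
The next result is a form, adapted to our torsor, of the specialization of Hirzebruch classes to Chern classes \cite{BSY}.

\begin{proposition}\label{Prop:Chern}
One has $\Phi_j(\nu;t)=\gamma_j(\nu)\,t^j+O(t^{j+1})$, where
\[
\gamma_j(\nu)=n^{-2j}\,\FM\big(c_j(\Lambda(n\nu))\big)
\]
for any $n\geq 1$ with $n\nu\in X^*(T)$.
\end{proposition}

\begin{proof}
Let $\cN\in\langle\cM\rangle$ be simple. The graded module $\gr^F\cN$ defines a coherent sheaf on $A\times\PP(\Omega_A)$, whose support cycle $\PP\CC(\cN)$ has codimension $g$. By the Koszul resolution, the class of this sheaf in $K$-theory is $\sum_p[\gr^F_{-p}\DR\cN]\boxtimes[\mathcal O(p)]$. Therefore
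\[
\sum_p\ch(\gr^F_{-p}\DR\cN)\,e^{ph}=[\PP\CC(\cN)]+(\text{terms of degree}>2g).
\]
Take the component in $H^{2g-2j}(A)$ and apply $\FM$. Since $j<g$ and $\Q[h]/h^g$ is the cohomology of $\PP(\Omega_A)$, we get
\begin{equation}\label{Eq:Chern}
\sum_p\ch_j(\cE^p(\cN))\,e^{pt}=\FM\big(c_j(\CC(\cN))\big)\,t^j+O(t^{j+1}).
\end{equation}

By Lemma \ref{Lem:Nondeg} (1), the only possible non-clean component of $\CC(\cN)$ is the zero section. So we may replace $\CC(\cN)$ by its clean part. A shift of $p$ does not affect (\ref{Eq:Chern}), so we may index the bundles by the eigenvalues of $\lambda$. Both sides are then additive in the character of $\omega(\cN)$. This proves the proposition for $\nu\in X^*(T)$ and $n=1$. The general case follows from $\Phi_j(n\nu;t)=n^j\Phi_j(\nu;nt)$.
\end{proof}

\begin{corollary}\label{Cor:Key}
Let $\nu\in\XX_\Q$.
\begin{enumerate}
\item If $j>m(\nu)$, then $\phi\big(\sum_{\langle w\nu,\lambda\rangle=a}(w\nu)^j\big)=0$ for every $a$.
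\item One has $\rho(\nu)\leq m(\nu)$.
\item The map $\phi$ kills the homogeneous $W$-invariants of positive degree.
\item There is a ring homomorphism $\psi$, from the $W$-invariants of the completion of $\Sym(\XX_\Q)$ to $R$, which kills the invariants of odd degree and satisfies $\psi\big(\sum_w(w\nu)^{2j}\big)=(2j)!\,\gamma_j(\nu)$ for all $\nu$. Here $\gamma_j:=0$ for $j\geq g$.
\end{enumerate}
\end{corollary}

\begin{proof}
By the Vandermonde determinant, a non-trivial linear combination of $m+1$ distinct exponentials $e^{at}$ vanishes to order at most $m$ at $t=0$. This gives (1).

For $j=\rho(\nu)$, the class $c_j(\Lambda(n\nu))$ is that of a non-zero effective cycle. So $\gamma_j(\nu)\neq0$, and (2) follows from (1).

The power sums $\sum_w(w\nu)^j$ span the invariants of degree $j$. Setting $t=0$ in Proposition \ref{Prop:Chern} thus gives (3).

For an invariant $f$, consider $f^\sharp:=\phi(f(\,\cdot+t\lambda))\in R[[t]]$. Proposition \ref{Prop:Chern}, applied to power sums, shows that $f^\sharp$ has no term in $R^jt^i$ with $i<j$. Let $\psi(f)$ be the sum over $j$ of the coefficients of its terms in $R^jt^j$. Then $\psi$ is multiplicative, and it has the stated values.
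\end{proof}

\subsection{Positivity}
Fix a smooth ample hypersurface $H\subset\hat A$ contained in $U$. For a dominant weight $\mu\in\XX$, let $L_\mu\subset L$ be the parabolic subgroup stabilizing the line of highest weight $\mu$. Put $\cF_\mu:=\cT|_H/L_\mu$, which is a smooth projective variety fibered over $H$. The weight $\mu$ defines a class in $H^2(\cF_\mu)$.

\begin{proposition}\label{Prop:Ample}
Let $\mu\in X^*(T)$ be dominant and non-zero. Let $E$ be the bundle associated with the top eigenspace of $\lambda$ on the irreducible representation of highest weight $\mu$. Then $E^\vee|_H$ is ample. Consequently, for every non-zero dominant $\mu\in\XX$, the class $-\mu$ is ample on $\cF_\mu$.
\end{proposition}

\begin{proof}
Let $\cN$ be a simple Hodge module realizing the representation, and let $Y$ be its support. The representation has dimension $>1$, so $\dim Y>0$. By Lemmas \ref{Lem:Nondeg} (1) and \ref{Lem:Sum} (2), the sum map $Y^g\to A$ is surjective. Let $\cS=F_p\cN$ be the first non-zero step of the Hodge filtration. It equals $\gr^F_p\DR\cN$. As $\cN$ has strict support $Y$, it is a torsion-free $\mathcal O_Y$-module \cite[\S3.2]{Saito}.

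We claim that $\FM(\cS)|_U\neq0$. Otherwise $\FM(\cS)$ has finite support, so $\cS$ is a homogeneous vector bundle \cite{Mukai}. Then $H^g(A,\cS\otimes\cL_u)\neq0$ for some $u$. By (\ref{Eq:Strict}), $H^g(A,\cN\otimes\LL_u)\neq0$. This forces the simple perverse sheaf underlying $\cN$ to be a shifted local system, which is negligible. The claim follows. Hence $E=\FM(\cS)|_U$, with fibers $E_u=H^0(A,\cS\otimes\cL_u)$.

For $y\in A$, let $\cL_y$ be the corresponding line bundle on $\hat A$. If $y\in Y$, each linear form on the fiber of $\cS$ at $y$ gives an evaluation map $E\to\cL_y$. As $\cS$ is torsion-free, these maps are jointly injective on each $E_u$ when $y$ runs over any dense open subset of $Y$. Similarly, let $A^0\subset A$ be a dense open subset. The products
\[
E^{\otimes g}\to\cL_{y_1+\dots+y_g},\qquad y_i\in Y,\quad y_1+\dots+y_g\in A^0,
\]
are jointly injective on each fiber.

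Since $g\geq3$, one has $\mathrm{Pic}^0(H)=A$. So we have shown that $(E^\vee)^{\otimes g}|_H$ is continuously globally generated. On a projective variety which is finite over an abelian variety, such a sheaf is ample \cite[Cor. 3.2]{Deb06}. Hence $E^\vee|_H$ is ample.

For the last assertion, replace $\mu$ by a multiple lying in $X^*(T)$. Then $\cF_\mu$ embeds in $\PP(E|_H)$, and $\mathcal O(1)$ restricts to $-\mu$.
\end{proof}

\noindent Let $\alpha_i$ and $\varpi_i$, $i\in\Delta$, be the simple roots and the fundamental weights. Put
\[
I:=\{i\in\Delta\;|\;\langle\alpha_i,\lambda\rangle>0\}.
\]

\begin{corollary}\label{Cor:Positivity}\leavevmode
\begin{enumerate}
\item The set $I$ meets every connected component of the Dynkin diagram $\Delta$. In particular $\wid(\nu)>0$ for $\nu\neq0$.
\item If $i\in I$, then $m(\varpi_i)\geq g-1$.
\item For each $i\in\Delta$, the flag variety of $G$ attached to $\varpi_i$ has dimension $\geq g-1$.
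\end{enumerate}
\end{corollary}

\begin{proof}
(1) Otherwise take for $\mu$ the highest root of a component missing $I$. Then $E$ is the adjoint bundle of the corresponding simple factor. It has trivial determinant, which contradicts Proposition \ref{Prop:Ample}.

(2) The weight $\varpi_i$ is $W_\lambda$-invariant, so $\cF_{\varpi_i}=H$ and $\phi(\varpi_i)^{g-1}\neq0$. It is also the only element of its $W$-orbit on which $\lambda$ is maximal. Apply Corollary \ref{Cor:Key} (1) with $j=g-1$.

(3) Let $D$ be this dimension. By Borel's presentation of the cohomology of the flag variety, $\varpi_i^{D+1}$ lies in the ideal generated by the $W$-invariants of positive degree, inside the ring of invariants of the stabilizer of $\varpi_i$. By Corollary \ref{Cor:Key} (3), it vanishes on $\cF_{\varpi_i}$. But $-\varpi_i$ is ample on this variety, which has dimension $\geq g-1$.
\end{proof}

\noindent The next estimate is a weak form of the Castelnuovo--de Franchis inequality of \cite{PP}. Its advantage is that the standard representation need not be a representation of $G$ itself. The proof uses the method of Bloch and Gieseker \cite{BG}.

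\begin{lemma}\label{Lem:BG}
Assume that $\Lie G$ is simple and classical. Let $k$ be the dimension of the top eigenspace of $\lambda$ on the standard representation. Then $k\geq g-2m(\varpi_1)$.
\end{lemma}

\begin{proof}
The weights of the top eigenspace form the orbit $W_\lambda\varpi_1$. Let $p_j$ and $e_j$ be the images under $\phi$ of their power sums and of their elementary symmetric functions, with $p_0=k$. Let $a$ be the largest integer with $p_a\neq0$. By Corollary \ref{Cor:Key} (1), $a\leq m(\varpi_1)$. Newton's identity $\sum_{i=0}^k(-1)^ie_ip_{a+k-i}=0$ reduces to $e_kp_a=0$.

The variety $\cF:=\cF_{\varpi_1}$ is a $\PP^{k-1}$-fibration over $H$, of dimension $g+k-2$. Its cohomology is free over that of $H$ with basis $1,\zeta,\dots,\zeta^{k-1}$, where $\zeta:=-\varpi_1$ is ample. Put $\theta:=\zeta^{k-1}+e_1\zeta^{k-2}+\dots+e_{k-1}$. Then $\zeta\theta=-e_k$, so $\zeta\theta p_a=0$.

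Suppose $k+2a\leq g-1$. Then $\theta p_a$ has cohomological degree $2(k-1+a)<\dim\cF$, and the hard Lefschetz theorem gives $\theta p_a=0$. Hence $p_a|_H=0$. As $2a\leq g-1$, the weak Lefschetz theorem gives $p_a=0$, a contradiction.
\end{proof}

\section{Proofs}\label{Sec:Proofs}

\noindent In this section $X$ is microlocally nondegenerate with trivial stabilizer. By Subsection \ref{Sec:Normalization} we may assume that it is normalized. Let $\mu$ be the highest weight of $V:=V_X$.

The variety $\Lambda_X$ is a clean component of $\CC(\delta_X)$ of multiplicity one. So there is a weight $\nu$ of $V$, of multiplicity one, with $Z_\nu=X$. After composing the homomorphism $x$ with an element of $W$, we may assume that $\nu$ is dominant. Corollary \ref{Cor:Key} (2) and (\ref{Eq:Width}) give
\[
d=r(\nu)\leq m(\nu)\leq\wid(\nu)\leq\wid(\mu)\leq d .
\]
Hence
\begin{equation}\label{Eq:Equality}
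d=m(\nu)=\wid(\nu)=\wid(\mu).
\end{equation}

\subsection{Proof of Theorem \ref{MTBis}}

\begin{lemma}\label{Lem:Split}
If $\nu=\nu_1+\nu_2$ with $\nu_1,\nu_2\in\XX\setminus\{0\}$ and $\wid(\nu_1)+\wid(\nu_2)\leq d$, then $X$ is a sum.
\end{lemma}

\begin{proof}
For $n$ sufficiently divisible, one has $[n]X\subset Z_{n\nu_1}+Z_{n\nu_2}$ and $\dim Z_{n\nu_i}\leq m(\nu_i)\leq\wid(\nu_i)$. Comparing dimensions, all these are equalities. By Corollary \ref{Cor:Positivity} (1), both summands have positive dimension. Conclude by (\ref{Eq:SumIsogeny}).
\end{proof}

\noindent Let $w_0$ be the longest element of $W$. On dominant weights, the width is the linear form $\langle\,\cdot\,,\lambda-w_0\lambda\rangle$. This form is positive on the $\alpha_i$ with $i\in I':=I\cup(-w_0I)$ and zero on the other simple roots. In particular the width is additive on dominant weights, and Lemma \ref{Lem:Split} shows:
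\begin{equation}\label{Eq:Fundamental}
\text{if $X$ is not a sum, then $\nu=\varpi_q$ for some $q\in\Delta$.}
\end{equation}

\begin{lemma}\label{Lem:Roots}
Let $\mu'=\varpi_q+\sum_{j\in J}n_j\alpha_j$ be dominant, where the $n_j$ are positive integers. Assume $\wid(\mu')=\wid(\varpi_q)$. Then $J$ is a union of connected components of $\Delta\setminus\{q\}$ which do not meet $I'$.
\end{lemma}

\begin{proof}
The equality of widths means that $J\cap I'=\emptyset$. By Corollary \ref{Cor:Positivity} (1), each connected component of $J$ therefore has a neighbor $i\notin J$. Any such neighbor satisfies $0\leq\langle\mu',\alpha_i^\vee\rangle<\langle\varpi_q,\alpha_i^\vee\rangle$, so $i=q$.
\end{proof}

\noindent Assume that $X$ is not a sum. By (\ref{Eq:Equality}) and (\ref{Eq:Fundamental}), Lemma \ref{Lem:Roots} applies to $\mu'=\mu$. It shows that $\mu$ is trivial on every simple factor other than the one containing $q$. As $V$ is faithful, this proves Theorem \ref{MTBis} (1).

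The groups $G_2$, $F_4$, $E_6$, $E_7$, $E_8$ have flag varieties of dimension $5$, $15$, $16$, $27$, $57$ respectively, each attached to a fundamental weight. So Theorem \ref{MTBis} (2) follows from Corollary \ref{Cor:Positivity} (3). \qed

\subsection{Proof of Theorem \ref{MT} (2)}
Assume that $g\geq59$ and that $X$ is not a sum. By Theorem \ref{MTBis}, $\Lie G$ is simple and classical. Let $N$ be the dimension of its standard representation. By Corollary \ref{Cor:Positivity} (3), $N\geq g$.

Let $\eps_1=\varpi_1,\eps_2,\dots,\eps_N$ be the weights of the standard representation, and put $\lambda_i:=\langle\eps_i,\lambda\rangle$. In types $B_n$, $C_n$, $D_n$ we number them so that $\eps_{N+1-i}=-\eps_i$. After applying a diagram automorphism, we may assume that $q\leq N/2$ in type $A$ and that $\lambda_n\geq0$ in type $D_n$. Thus $\lambda_1\geq\dots\geq\lambda_N$. Let $J$ be the support of $\mu-\nu$, as in Lemma \ref{Lem:Roots}. There are three cases, according to the node $q$.

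\subsubsection{The first node}\label{Sec:First}
Let $q=1$. The diagram $\Delta\setminus\{1\}$ is connected. So if $J\neq\emptyset$, Lemma \ref{Lem:Roots} gives $I=\{1\}$. Then the $\lambda_i$ take at most three values, so $m(\varpi_1)\leq2$. This contradicts Corollary \ref{Cor:Positivity} (2). Hence $\mu=\varpi_1$ and $G$ is big.

\subsubsection{Wedge powers}
Let $q\geq2$, and assume that $q$ is not a spin node, so that $\varpi_i=\eps_1+\dots+\eps_i$ for $i\leq q$. We show that this case does not occur.

For $i\leq q$, put $a_i:=\lambda_i-\lambda_{N+1-i}$. These integers satisfy $a_1\geq\dots\geq a_q\geq0$, and $\wid(\varpi_i)=a_1+\dots+a_i$. Also $\wid(\eps_q)=a_1$. If $a_q=a_1$, Lemma \ref{Lem:Split} applies to $\nu=\varpi_{q-1}+\eps_q$ and $X$ is a sum. So there is $k<q$ with $a_1=\dots=a_k>a_{k+1}$.

Then $k\in I$, or else the type is $A$ and $N-k\in I$. In type $A$ one has $m(\varpi_{N-k})=m(\varpi_k)$. So in both cases Corollary \ref{Cor:Positivity} (2) gives
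\[
g-1\leq m(\varpi_k)\leq ka_1\leq d-a_{k+1}\leq g-1-a_{k+1}.
\]
It follows that $a_{k+1}=0$ and $d=g-1=m(\varpi_k)=ka_1$. In particular
\[
\lambda_1=\dots=\lambda_k\;\geq\;\lambda_{k+1}=\dots=\lambda_{N-k}\;\geq\;\lambda_{N-k+1}=\dots=\lambda_N .
\]

Suppose that both inequalities are strict. Then $a_1\geq2$ and $m(\varpi_1)\leq2$. Lemma \ref{Lem:BG} gives $g-1\geq2k\geq2(g-4)$, which is false.

So exactly one inequality is strict, which can only happen in type $A$. Then $m(\varpi_1)=1$ and $m(\varpi_k)=k$, so $k=g-1$ and $q\geq g$. The set $I$ consists of a single node $i_0\in\{k,N-k\}$. The set $I'=\{k,N-k\}$ meets both components of $\Delta\setminus\{q\}$. Hence $J=\emptyset$ and $V=\bigwedge^q\C^N$.

We now use that $\delta_X$ is real. Complex conjugation of the coefficients is an antilinear tensor autoequivalence $Q\mapsto\overline Q$ of $\langle\delta_X\rangle$. It therefore permutes the simple objects through a diagram automorphism. It preserves characteristic cycles and reverses the sequence of Hodge numbers.

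Consider an irreducible representation of $G$ whose highest weight is a positive multiple of $\varpi_{i_0}$. Its top $\lambda$-eigenspace has dimension $1$. Its bottom eigenspace has dimension $>1$, because $i_0\neq N/2$. So the diagram automorphism is not trivial, and $\overline Q\simeq Q^\vee$ for all $Q$. This has two consequences.
\begin{itemize}
\item[-] The representation $V$ is self-dual, so $N=2q$. The invariant form on $\bigwedge^q\C^{2q}$ is $(-1)^q$-symmetric. By Fact \ref{Fact:Basic} (3), $q\equiv g-1\bmod2$. Hence $q\geq g+1$.
\item[-] All the characteristic cycles in $\langle\delta_X\rangle$ are invariant under $-1$ on $A$. So the multiset of the points $y_i:=x(\eps_i)\in A(\C)\otimes\Q$ is invariant under $-1$. We renumber the $\eps_i$ so that $y_{q+i}=-y_i$ for $1\leq i\leq q$.
\end{itemize}

Pulling back invariant forms attaches to each point $y\in A(\C)$ a tensor $dy\in\Lie A\otimes_\C\Omega_{\C/k_0}$. It is additive in $y$, and its rank is the transcendence degree of $k_0(y)$ over $k_0$. By Corollary \ref{Cor:Key} (2), each $dy_i$ has rank at most $m(\varpi_1)=1$. Therefore
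\[
\textstyle\bigwedge^{g-1}\big(t_1dy_1+\dots+t_qdy_q\big)
\]
is a linear combination of square-free monomials of degree $g-1$ in the $t_i$. It is non-zero, since $r(\nu)=g-1$.

As $q-2\geq g-1$, we may assume that it remains non-zero after setting $t_{q-1}=t_q=0$. Having degree at most one in each variable, it is then non-zero at some point $(t_1,\dots,t_{q-2})\in\{\pm1\}^{q-2}$. Let $\nu_0$ be the sum, over $i\leq q-2$, of $\eps_i$ if $t_i=1$ and of $\eps_{q+i}$ if $t_i=-1$. Then
\[
\nu':=\nu_0+\eps_{q-1}+\eps_{2q-1},\qquad \nu'':=\nu_0+\eps_q+\eps_{2q}
\]
are distinct weights of $V$, with $r(\nu')=r(\nu'')=g-1$. Hence $Z_{\nu'}=Z_{\nu''}=X$.

The point $x(\nu')-x(\nu'')$ is torsion, hence defined over $k_0$. So it stabilizes $X$, and it must be zero. By Fact \ref{Fact:Weights}, $\Lambda_X$ has multiplicity at least $2$ in $\CC(\delta_X)$. This is a contradiction.

\subsubsection{Spin nodes}
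It remains to treat $q=n$ in type $B_n$ and $q\in\{n-1,n\}$ in type $D_n$. We must show that $d\geq g-2$ and that $\mu=\nu$.

The numbers $\lambda_1\geq\dots\geq\lambda_n\geq0$ are all integers or all half-integers. Let $s\geq1$ be the number of distinct non-zero values among them, and let $k$ be the multiplicity of $\lambda_1$. Then $m(\varpi_1)\leq2s$, so $k\geq g-4s$ by Lemma \ref{Lem:BG}. The orbit of $\nu$ consists of weights $\frac12(\pm\eps_1\pm\dots\pm\eps_n)$, with at most a parity condition on the signs. Hence
\[
g-1\geq d=\wid(\nu)\geq\lambda_1+\dots+\lambda_{n-2}.
\]

\smallskip\noindent\emph{Step 1: $s=1$.} Suppose $s\geq2$. The sum $\lambda_1+\dots+\lambda_{n-2}$ contains at least $k-1$ copies of $\lambda_1\geq s-\frac12$. It also contains each of the $s-2$ largest values. This gives the two inequalities
\[
g-1\geq(g-4s-1)\big(s-\tfrac12\big),\qquad g-1\geq\sum_{i=3}^s\big(i-\tfrac12\big)=\frac{s^2-4}2 .
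\]
The first one reads $g-1\leq4s+4+12/(2s-3)$. For $s=2$ it gives $g\leq25$. For $s\geq3$, the two together give $g\leq4s+9\leq4\sqrt{2g+2}+9$, that is $g\leq49$. Both contradict $g\geq59$.

\smallskip\noindent\emph{Step 2: $d\geq g-2$ when $k=n$.} Here $I=\{n\}$, so $m(\varpi_n)\geq g-1$. In type $D_n$ one has $m(\varpi_n)=\lfloor n/2\rfloor$ and $m(\varpi_{n-1})=\lfloor(n-1)/2\rfloor$. So in all cases $d=m(\nu)\geq g-2$.

\smallskip\noindent\emph{Step 3: $d\geq g-2$ when $k<n$.} We compute with characteristic classes, in the spirit of the treatment of spin representations in \cite{JKLM}. The $2^n$ weights $\frac12(\pm\eps_1\pm\dots\pm\eps_n)$ form one or two $W$-orbits. On each of them $m=k$, so $k=d$. Let $\sigma=\sum_j\sigma_j$, with $\sigma_j\in R^j$, be the image under $\psi$ of the sum of their exponentials. This sum is
\[
2^n\exp\Big(\sum_{i=1}^n\log\cosh\frac{\eps_i}2\Big),\qquad\text{where}\quad \log\cosh\frac z2=\frac{z^2}8-\frac{z^4}{192}+\cdots .
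\]
By Corollary \ref{Cor:Key}, $\sigma_j=0$ for $j>d$. By Proposition \ref{Prop:Chern}, $\sigma_d$ is the transform of an effective $\Q$-cycle having a component $[n']X$, for some $n'\geq1$.

Put $c:=\rho(\eps_1)$. Then $c\leq m(\eps_1)=2$. Also $c\geq1$, because the $\eps_i$ span $\XX_\Q$ and $r(\nu)>0$. By Corollary \ref{Cor:Key} (4),
\[
\sigma=2^n\exp(\tau_1+\dots+\tau_c),
\]
where $\tau_j\in R^j$ is a non-zero multiple of $\gamma_j(\eps_1)$. In particular $\pm\tau_c$ is the transform of a non-zero effective $\Q$-cycle of dimension $c$. Differentiating with respect to the grading gives $j\sigma_j=\sum_{i=1}^ci\,\tau_i\sigma_{j-i}$.

Suppose $d+c\leq g-1$. Taking $j=d+c$, we find $\tau_c\sigma_d=0$ in $H^{2(d+c)}(\hat A)$. So the Pontryagin product of the two effective cycles above is zero. But $[n']X$ is nondegenerate by Lemma \ref{Lem:Nondeg} (1), so this contradicts Lemma \ref{Lem:Sum} (2). Hence $d\geq g-c\geq g-2$.

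\smallskip\noindent\emph{Step 4: $\mu=\nu$.} Suppose $J\neq\emptyset$. The diagram $\Delta\setminus\{q\}$ is connected, so $J=\Delta\setminus\{q\}$ and $I=\{q\}$. As $\lambda_n\geq0$, this forces $q=n$. Write $\mu-\nu=\sum_i\beta_i\eps_i$. The integers $\beta_1\geq\dots\geq\beta_n$ have sum $0$ and are not all zero, so $\beta_n\leq-1$.

In type $B_n$, this contradicts the dominance of $\mu$. In type $D_n$, dominance gives $\beta_{n-1}+\beta_n\geq-1$, which forces $\mu-\nu=\eps_1-\eps_n$. The multiplicity of $\nu$ in $V$ is then that of the zero weight in the adjoint representation of $\mathfrak{sl}_n$, namely $n-1>1$. This is again a contradiction, and Theorem \ref{MT} (2) is proved. \qed

\subsection{Proof of Theorem \ref{MT} (1)}
Suppose that $X=Y_1+Y_2$ with $d_i:=\dim Y_i>0$ and that $G_X$ is big. The $Y_i$ have trivial stabilizers, and $d_1+d_2=d$ by Lemma \ref{Lem:Sum} (1). We may assume that the pair $(Y_1,Y_2)$ is normalized.

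By the decomposition theorem, $\delta_X$ is a direct summand of $\delta_{Y_1}*\delta_{Y_2}$, also as a Hodge module. So $G=G(\delta_X)$ is a quotient of $G(\delta_{Y_1}\oplus\delta_{Y_2})$, compatibly with the Hodge cocharacters. In particular $X$ is normalized. By Corollary \ref{Cor:Positivity} (3), $\dim V\geq g$. So $\Lie G$ is simple and classical, and we may take $\mu=\varpi_1$.

View $\Lie G$ as a simple factor of the Lie algebra of $G(\delta_{Y_1}\oplus\delta_{Y_2})$. Let $\mu_i$ be the restriction to this factor of the highest weight of $V_{Y_i}$. Widths add over the simple factors, so $\wid(\mu_i)\leq d_i$ by (\ref{Eq:Width}). Since $V\subset V_{Y_1}\otimes V_{Y_2}$, the weight $\mu_1+\mu_2-\varpi_1$ is a sum of simple roots. By (\ref{Eq:Equality}),
\[
d=\wid(\varpi_1)\leq\wid(\mu_1)+\wid(\mu_2)\leq d_1+d_2=d .
\]
So $\wid(\mu_i)=d_i>0$, and Lemma \ref{Lem:Roots} applies to $\mu'=\mu_1+\mu_2$. The argument of \ref{Sec:First} then gives $\mu_1+\mu_2=\varpi_1$. This is impossible for two non-zero dominant weights. \qed

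\section{Geometric applications}\label{Sec:App}

\subsection{Degeneracy loci}
Let $S$ be a smooth connected complex variety with generic point $\eta$. Let $\cX\to S$ be an abelian scheme and let $\cY\subset\cX$ be a closed subscheme, flat over $S$ with geometrically integral fibers. Let $\cP$ be a universally locally acyclic relative perverse sheaf on $\cX/S$ whose restriction to each geometric fiber is $\delta_{\cY_{\bar s}}$. Such a $\cP$ exists if $\cY\to S$ is smooth, and in general after shrinking $S$.

By \cite[\S3]{CL}, cospecialization gives inclusions $G_{\cY_s}\subset G_{\cY_{\bar\eta}}$, compatible with the representations. The locus $S_\cP^{\mathrm{geo},\circ,\mathrm{der}}$ where the inclusion is strict is not Zariski-dense \cite[\S1]{CL}. To apply our results to $\cY_{\bar\eta}$, we fix isomorphisms $\overline{\Q}_\ell\simeq\C$ and $\overline{\C(S)}\simeq\C$.

\begin{corollary}\label{Cor:Families}
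Assume that the relative dimensions $g$ of $\cX$ and $d$ of $\cY$ satisfy $g\geq59$ and $0<d\leq g-3$. Let $s\in S(\C)$. Assume that $\cY_{\bar\eta}$ and $\cY_s$ are microlocally nondegenerate with trivial stabilizers, and that $\cY_{\bar\eta}$ is not a sum. Then $s\in S_\cP^{\mathrm{geo},\circ,\mathrm{der}}$ if and only if one of the following holds:
\begin{enumerate}
\item $\cY_s$ is a sum;
\item $\cY_s$ is symmetric and $\cY_{\bar\eta}$ is not.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{MT}, $G_{\cY_{\bar\eta}}$ is big, and $G_{\cY_s}$ is big if and only if $\cY_s$ is not a sum. If both groups are big, Fact \ref{Fact:Basic} (3) shows that the inclusion is strict exactly in case (2).
\end{proof}

\noindent For a family of subvarieties in a fixed simple abelian variety, the nondegeneracy assumptions are automatic.

\subsection{Sum maps}

\begin{corollary}\label{Cor:SumMaps}
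Assume $g\geq59$. Let $X\subset A$ be microlocally nondegenerate with trivial stabilizer, and let $p\geq2$ with $pd<g$. Then the sum map $f:\Sym^pX\to A$ is birational onto its image if and only if $X$ is not a sum.
\end{corollary}

\begin{proof}
If $X=Y_1+Y_2$, the identity $(y_1+y_2)+(y_1'+y_2')=(y_1+y_2')+(y_1'+y_2)$ shows that $f$ is not birational onto its image.

Suppose that $X$ is not a sum. As $d\leq g-3$, the group $G_X$ is big. If $X$ is symmetric, translate it so that $X=-X$. By Lemmas \ref{Lem:Sum} and \ref{Lem:Nondeg}, the image $Z$ of $f$ has dimension $pd$ and finite stabilizer. In particular, no simple perverse sheaf with support $Z$ is negligible.

Let $Q$ be the $p$-th symmetric convolution power of $\delta_X$ if $d$ is even, and its $p$-th exterior power if $d$ is odd. Over a dense open subset of $Z$, the complex $Q$ is a shift of the permutation local system $f_*\C$. So each irreducible constituent of this local system gives a simple summand of $Q$ in $\langle\delta_X\rangle$ with support $Z$.

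If $G_X=\mathrm{SL}(V_X)$, the representation $\omega(Q)$ is irreducible. In the other cases, by Fact \ref{Fact:Basic} (3), it is a symmetric power for an orthogonal group or an exterior power for a symplectic group. It is then the direct sum of at most one irreducible representation and of a subrepresentation of $V_X^{\otimes(p-2)}$. The latter corresponds to a perverse sheaf with support of dimension $<pd$.

In all cases $f_*\C$ is therefore irreducible. Since it contains the constant local system, $f$ has degree one.
\end{proof}

\end{document}
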